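\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\divv}{div}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bq}{\mathbf q}
\newcommand{\bk}{\mathbf k}
\newcommand{\bn}{\mathbf n}
\newcommand{\bc}{\mathbf c}
\newcommand{\bg}{\mathbf g}
\newcommand{\be}{\mathbf e}
\newcommand{\bU}{\mathbf U}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bom}{\boldsymbol\omega}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\,\mathrm d}
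\newcommand{\nm}[1]{\langle #1\rangle}

\begin{document}
\title{Finite-time collision of a rigid ball with a wall in a compressible Navier--Stokes fluid under no-slip boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a rigid ball in a three-dimensional compressible viscous fluid can strike a flat wall in finite time and with nonzero speed, although the fluid adheres to both surfaces. In an incompressible fluid this is known to be impossible. The result covers the isothermal gas and, more generally, pressure laws of linear growth. It holds for all physical viscosities, any mass of the ball and any approach speed, without symmetry, provided that the initial gap is small. The solution is classical until the impact, and the drag grows only logarithmically. Following Wang and Zhong (arXiv:2611.01792), we split off the harmonic part of the effective viscous flux that is produced by the pressure. We show that the closing of the gap makes this part small, so that pressure damping controls the density.
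\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\mathbb R^3$ be a smooth bounded container with a flat bottom:
\[
 \{\bx=(\bx',x_3):|\bx'|<2,\ 0<x_3<4\}\subset\Omega\subset\{x_3>0\}.
\]
It contains a rigid ball $B(t)$ of radius one, mass $m>0$ and moment of inertia $J>0$. The ball has center $\bc=(\bc',1+h)$ and angular velocity $\bom$, so that $h=h(t)$ is its distance from the bottom. A barotropic fluid with density $\rho$ and velocity $\bu$ fills $\Omega_t=\Omega\setminus\overline{B(t)}$. The coupled motion obeys
\begin{equation}\label{sys}
\begin{cases}
 \rho_t+\divv(\rho\bu)=0,\qquad \rho(\bu_t+\bu\cdot\nabla\bu)=\divv\mathbb T+\rho\bg\qquad\text{in }\Omega_t,\\[0.3em]
 \displaystyle m\ddot\bc=\int_{\partial B(t)}\mathbb T\bn\dd S+m\bg,\qquad J\dot\bom=\int_{\partial B(t)}\bn\times\mathbb T\bn\dd S.
\end{cases}
\end{equation}
Here $\bn=(\bx-\bc)/|\bx-\bc|$, the gravity $\bg$ is a constant vector, possibly zero, and
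\[
 \mathbb T=\mu(\nabla\bu+\nabla\bu^\top)+(\lambda\divv\bu-P)I,\qquad \mu>0,\quad 2\mu+3\lambda\ge0.
\]
The pressure $P=P(\rho)$ is smooth on $(0,\infty)$ and satisfies
\begin{equation}\label{press}
 P'>0,\qquad \sup_{\rho\ge1}\Big(P'(\rho)+\frac1{P'(\rho)}+\rho|P''(\rho)|\Big)<\infty.
\end{equation}
The main example is the isothermal gas $P=a\rho$, which is the usual model for thin gas films. We impose the no-slip conditions
\begin{equation}\label{bc}
 \bu=\mathbf0\ \text{ on }\partial\Omega,\qquad \bu=\bU:=\dot\bc+\bom\times(\bx-\bc)\ \text{ on }\partial B(t).
\end{equation}
With $\bxi:=(\dot\bc,\bom)$, the initial conditions are
\begin{equation}\label{ic}
 (\rho,\bu,\bxi)|_{t=0}=(\rho_0,\bu_0,\bxi_0),\qquad \bc(0)=(\mathbf 0,1+h_0).
\end{equation}

\subsection{Background and motivation}

In an incompressible fluid, a unit ball approaching a wall meets a drag of about $6\pi\mu|\dot h|/h$ \cite{Br,CB}. Since $1/h$ is not integrable, no finite momentum brings the ball into contact. This is the no-collision paradox. The singular drag arises because the fluid has to be squeezed out of the gap. A gas may instead stay in the gap and be compressed. Does compressibility alone, with smooth surfaces and no slip, allow a collision?

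To answer this question one must control a density that becomes unbounded between two no-slip walls. The usual tool is the effective viscous flux $F=(2\mu+\lambda)\divv\bu-P$, for which \eqref{bc} gives no boundary condition. In the unit disk, Wang and Zhong \cite{WZ} isolated the part of $F$ that is produced by the pressure. It is harmonic and equals, up to a constant,
\begin{equation}\label{berg}
 -\frac{2\mu}{3\mu+\lambda}\operatorname{Re}\mathcal BP,
\end{equation}
where $\mathcal B$ is the Bergman projection. When $\lambda/\mu$ is large, this part is dominated by the pressure, and their density estimate closes.

Formula \eqref{berg} points to a second source of smallness. By the mean-value property, $\mathcal BP$ is constant whenever $P$ is radial. The harmonic part therefore responds only to variations of the pressure \emph{along} the wall. In a closing gap such variations die out when they are measured on the scale of the gap. This observation is the basis of our proof.

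\subsection{Related work}

For incompressible fluids the paradox is a theorem. It was proved by Hillairet \cite{Hi} for a disk and by Hillairet and Takahashi \cite{HT} for a ball above a plane. Starovoitov \cite{St} showed that a smooth body can touch the boundary only with zero velocity. Collisions do occur if the body has a rough tip \cite{GH}, if slip is allowed \cite{GHW}, or in certain grazing geometries \cite{HT2}.

For compressible fluids, weak solutions were constructed up to collision by Desjardins and Esteban \cite{DE}, and regardless of collisions by Feireisl \cite{Fe}. Strong solutions away from contact were studied in \cite{BG,HM}. The closest result to ours is due to Jin, Ne\v casov\'a, Oschmann and Roy \cite{JNOR}. They proved collision, for $P=\rho^\gamma$ with $\gamma>3$, of a heavy body whose tip has the shape $x_3=|\bx'|^{1+\theta}$ with $\theta$ small. There, as in \cite{GH}, the cause is the roughness of the tip, and the ball is excluded. The influence of compressibility on the lubrication force was examined by formal asymptotics in \cite{KS,GCK}. To our knowledge, it has remained open whether a ball can reach a no-slip wall from a positive distance in a compressible Navier--Stokes fluid.

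Besides \cite{WZ} and its half-plane counterpart \cite{WZ0}, our method borrows from several sources. The splitting of the velocity by Dirichlet problems for the Lam\'e operator appears in \cite{SWZ}. H\"older estimates for the density near a no-slip wall were used by Perepelitsa \cite{Pe} and by Fan and Li \cite{FL}. The recovery of a normal derivative from tangential ones goes back to Matsumura and Nishida \cite{MN}, and the use of the equation for the acceleration to Hoff \cite{Ho}.

\subsection{Notation and main results}

\begin{itemize}
\item A dot denotes the material derivative $\partial_t+\bu\cdot\nabla$. We set $\nu=2\mu+\lambda$, $\cL=\mu\Delta+(\mu+\lambda)\nabla\divv$, $(\nabla\bu)_{ij}=\partial_ju^i$ and $\nabla'=(\partial_1,\partial_2)$. A prime on a vector denotes its horizontal part.

\item The velocity of the lowest point of the ball is $\bk=\dot\bc-\bom\times\be_3=(\bk',\dot h)$. The local width of the fluid region is measured by
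\[
 \ell(\bx,t):=h+\tfrac12|\hat\bx|^2,\qquad \hat\bx:=\bx-(\bc',0).
\]

\item Let $\alpha=3/4$. The \emph{cell} at $(\bx,t)$ is the part of $\Omega_t$ within distance $\kappa_0\ell(\bx,t)$ of $\bx$. We write $\nm{f}_j(\bx,t)$ for the $C^{j,\alpha}$ norm of $\by\mapsto f(\bx+\ell(\bx,t)\by,t)$ on the rescaled cell. The constant $\kappa_0=\kappa_0(\Omega)$ is so small that, on a cell of twice the radius, $\ell$ varies by a factor of at most two and $\partial\Omega_t$ is either absent or a single graph.

\item Constants $c,C$ may depend on $\Omega,\mu,\lambda,P,m,J,\bg$ and on the number $\Lambda$ below, but never on $h_0$ or $t$. We write $f\simeq g$ if $cg\le f\le Cg$.
\end{itemize}

\begin{definition}
A solution of \eqref{sys}, \eqref{bc}, \eqref{ic} is \emph{classical} on $[0,T]$ if $\overline{B(t)}\subset\Omega$, $\bxi\in C^{1+\alpha/2}[0,T]$, and, on the closure of the space-time fluid region,
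\[
 \rho>0,\qquad \rho,\nabla\rho\in C^{\alpha,\alpha/2},\qquad \bu\in C^{2+\alpha,1+\alpha/2}.
\]
The data are \emph{compatible} if $\bu_0\in C^{2,\alpha}$ satisfies \eqref{bc} and the initial acceleration
\[
 \mathbf a_0:=\rho_0^{-1}\big(\cL\bu_0-\nabla P(\rho_0)\big)+\bg
\]
equals $\mathbf 0$ on $\partial\Omega$ and $\bU_t+\bU\cdot\nabla\bU$ on $\partial B(0)$, where $\dot\bxi(0)$ is computed from \eqref{sys}.
\end{definition}

\begin{theorem}\label{t1}
Assume \eqref{press} and let $\Lambda>1$. There exist $h_*>0$ and $C$ with the following property. Let $0<h_0\le h_*$, and let the data be compatible and satisfy
\begin{equation}\label{data}
 \rho_0\ge\Lambda^{-1},\quad \|\rho_0\|_{C^2}\le\Lambda,\quad |\bxi_0|\le\Lambda,\quad \dot h(0)\le-\Lambda^{-1},\quad \nm{\bu_0}_1\le\Lambda,\quad \nm{\mathbf a_0}_1\le h_0^{-1/2}.
\end{equation}
Then there is a unique classical solution on an interval $[0,T_*)$ with $T_*\le2\Lambda h_0$, and
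\begin{equation}\label{hit}
 \lim_{t\uparrow T_*}h(t)=0,\qquad \Big|\lim_{t\uparrow T_*}\bxi(t)-\bxi_0\Big|\le Ch_0\log\frac1{h_0}\le\frac1{2\Lambda}.
\end{equation}
In particular, the ball strikes the wall with nonzero speed. For $0\le t<T_*$,
\begin{gather}
 \rho\simeq1+\frac{h_0}{\ell},\qquad |\bu|+\ell|\nabla\bu|\le C,\label{bounds}\\
 \Big|\int_{\partial B(t)}\mathbb T\bn\dd S+2\pi\big(\mu\bk',\nu\dot h\big)\log\frac1h\Big|\le Ch_0\log\frac1h+C\log\frac1{h_0}.\label{drag}
\end{gather}
\end{theorem}

The hypotheses can be met for any smooth positive density and any downward motion of the ball.

\begin{theorem}\label{t2}
Assume \eqref{press}. Let $\rho_0\in C^\infty(\overline\Omega)$ be positive and let $\bxi_0$ be such that $\dot h(0)<0$. For every sufficiently small $h_0$ there is a smooth compatible $\bu_0$, bounded independently of $h_0$, for which the conclusions of Theorem \ref{t1} hold.
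\end{theorem}

\begin{remark}
By \eqref{drag}, the incompressible drag $6\pi\mu|\dot h|/h$ is replaced, as $h\to0$, by $\big(2\pi\nu|\dot h|+O(h_0)\big)\log(1/h)$. The density under the ball grows like $h_0/h$. The dissipation rate is $O(\log(1/h))$ and is therefore integrable up to the impact.
\end{remark}

\begin{remark}
In contrast with \cite{JNOR}, the body is smooth and need not be heavy. It may also slide and spin. In contrast with \cite{Pe,WZ}, the ratio $\lambda/\mu$ need not be large. The last two conditions in \eqref{data} are size conditions on the local scale $\ell$. They allow $|\nabla\bu_0|\simeq1/h_0$ in the gap, as \eqref{bc} requires.
\end{remark}

\begin{remark}
Condition \eqref{press} allows laws that agree with $a\rho^\gamma$ up to any prescribed density, but not the pure power law with $\gamma>1$. Formally, the pressure force is then of order $h^{1-\gamma}$, which suggests collision for $\gamma<2$. We do not prove this. Nor do we treat large initial gaps or the motion after the impact.
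\end{remark}

\subsection{Strategy of the proof}

In the gap we expect each vertical column of gas to be compressed uniformly, so that $\nabla\bu\approx\ell^{-1}\bk\otimes\be_3$ and $\rho\ell$ is nearly constant along particle paths. This picture is correct if the error
\begin{equation}\label{A}
 A:=\nabla\bu-\ell^{-1}\bk\otimes\be_3
\end{equation}
is small in $L^1_tL^\infty_\bx$. The obstacle is that the pressure, of size $h_0/(T_*-t)$, is not integrable in time. Density variations across the gap must therefore be shown to decay. The identity
\[
 \nu(\partial_t+\bu\cdot\nabla)\log\rho+P=-F
\]
provides damping, but only if the variation of $F$ is smaller than that of $P$. General elliptic estimates give the two the same size. The required gain comes from three facts.
\begin{itemize}
\item[(i)] \emph{The harmonic part of the flux.} Its full gradient is bounded by $\nabla'P$, up to a curvature term that is integrable in time (Lemma \ref{lflux}).
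\item[(ii)] \emph{Flattening.} The horizontal part of $\ell\nabla\log\rho$ decays at the rate $|\dot h|/\ell$. In the gap this rate exceeds the pressure by a factor of order $1/h_0$ (Lemma \ref{lden}).
\item[(iii)] \emph{Inertia.} Its contribution to the flux is small because the local Reynolds number $\rho\ell$ is small near the contact point, while elsewhere the time interval is short (Lemma \ref{lacc}).
\end{itemize}
Together these give an error of size $(T_*-t)^{-1+\sigma}$ with $\sigma\simeq h_0$, which is just integrable.

Section \ref{s2} contains the linear estimates and the decomposition of the flux. Section \ref{s3} closes the bootstrap argument, and Section \ref{s4} proves the theorems.

\section{Preliminaries}\label{s2}

\subsection{Auxiliary results and inequalities}

We rely on two classical results. In their local forms, $\bv$ vanishes on the physical boundary and the left side is taken on a smaller concentric set than the right side.
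\begin{itemize}
\item[(E)] \cite{ADN,GM} If $\cL\bv=\divv\mathbb G$, then $\|\bv\|_{C^{1,\alpha}}\le C(\|\bv\|_{L^2}+\|\mathbb G\|_{C^\alpha})$. If $\cL\bv=\mathbf f$, then $\|\bv\|_{C^{2,\alpha}}\le C(\|\bv\|_{L^2}+\|\mathbf f\|_{C^\alpha})$.
\item[(P)] \cite{So}, \cite[Chapter VII]{LSU} The Dirichlet problem for a strongly parabolic second-order system with H\"older coefficients and compatible data is uniquely solvable, with the corresponding estimates, in $C^{2+\alpha,1+\alpha/2}$ and in $W^{2,1}_6$. Locally, a solution with source $\mathbf f$ satisfies
\[
 \|\bv\|_{W^{2,1}_6}\le C\big(\|\bv\|_{L^2}+\|\mathbf f\|_{L^6}+\|\bv(0)\|_{W^{5/3}_6}\big).
\]
The last term is present only if the cylinder reaches $t=0$.
\end{itemize}
Note that $C^{1,\alpha}\subset W^{5/3}_6$. Since $6>3+2$, the right side in (P) also bounds $\sup(|\bv|+|\nabla\bv|)$.

\begin{lemma}\label{lloc}
Compatible data with $0<\rho_0\in C^{1,\alpha}$ generate a unique classical solution. Its existence time is bounded below in terms of upper bounds for $\|\rho_0\|_{C^{1,\alpha}}$, $\|1/\rho_0\|_{L^\infty}$, $\|\bu_0\|_{C^{2,\alpha}}$ and $1/\operatorname{dist}(B(0),\partial\Omega)$. If $\mathbf a_0\in C^{1,\alpha}$, then $\dot\bu\in W^{2,1}_6$ and $\ddot\bxi\in L^\infty$ on every compact interval of existence.
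\end{lemma}

\begin{proof}
We use the standard Lagrangian argument; compare \cite{BG,HM}. Let $\mathbf V$ be the Lagrangian velocity, $X=\by+\int_0^t\mathbf V$ the flow, and $R(t)$ the rotation of the ball. Then $\rho\circ X=\rho_0/\det\nabla X$, and on the fixed domain $\Omega_0$,
\begin{equation}\label{lag}
\begin{gathered}
 \rho_0\mathbf V_t=\divv\mathbb S+\rho_0\bg,\qquad \mathbf V|_{\partial\Omega}=\mathbf 0,\qquad \mathbf V|_{\partial B(0)}=\dot\bc+\bom\times R\bn,\\
 m\ddot\bc=\int_{\partial B(0)}\mathbb S\bn\dd S+m\bg,\qquad J\dot\bom=\int_{\partial B(0)}R\bn\times\mathbb S\bn\dd S.
\end{gathered}
\end{equation}
The Piola stress has the form $\mathbb S=\mathbb A(\nabla X)\nabla\mathbf V+\mathbb B(\nabla X,\rho_0)$ with $\mathbb A$ and $\mathbb B$ smooth.

Given $(\mathbf V,\bxi)\in C^{2+\alpha,1+\alpha/2}\times C^{1+\alpha/2}$ with the prescribed initial values, define a new $\bxi$ by the second line of \eqref{lag}. Then define a new $\mathbf V$ by (P), keeping only $\mathbb A(I)\nabla\mathbf V$ implicit. The functions $\nabla X-I$ and $\nabla^2X$ are $O(T^{1-\alpha/2})$ in $C^{\alpha,\alpha/2}$. The stress is $C^{(1+\alpha)/2}$ in time, so differences of forces gain a factor $T^{1/2}$ in $C^{\alpha/2}$. The map is therefore a contraction for small $T$.

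For the last assertion, regard $\mathbb A$, $\mathbb B$ and $R$ as given by the solution, so that \eqref{lag} is linear. The functions $\mathbb A,\mathbb B$ and their spatial gradients are $C^1$ in time, and $R\in C^2$. Formal differentiation in $t$ gives a linear problem for $(\mathbf V_t,\dot\bxi)$ with $\mathbf V_t(0)=\mathbf a_0$. In this problem the undifferentiated unknowns are time integrals of the new ones, and $\ddot\bxi$ is controlled by $\sup|\nabla\mathbf V_t|$ and lower-order terms. Both kinds of terms gain a power of $T$ in $L^6$. By (P), the problem is solvable in $W^{2,1}_6$ on successive short intervals. The time primitive of its solution satisfies the linear problem \eqref{lag}. Since $\mathbb A\nabla\mathbf V:\nabla\mathbf V\ge0$, the energy identity for the difference shows that this primitive is $(\mathbf V,\bxi)$.
\end{proof}

From now on $h_0$ is small, $K:=\log(1/h_0)$, and we work on an interval $[0,T]$ on which
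\begin{equation}\label{H}
 h>0,\qquad |\bxi|\le2\Lambda,\qquad \dot h\le-(2\Lambda)^{-1}.
\end{equation}
Thus $T\le2\Lambda h_0$.

In $\{|\hat\bx|<1/2\}$ the fluid region is $\{0<x_3<H\}$, where $H=h+1-\sqrt{1-|\hat\bx'|^2}$. There, for each $j$,
\begin{equation}\label{geo}
 \nm{x_3}_j\le C\ell,\qquad \nm{H^{-1}}_j\le C\ell^{-1},\qquad \nm{\nabla H}_j\le C\ell^{1/2},\qquad \nm{H-\ell}_j\le C\ell^2.
\end{equation}
Throughout $\Omega_t$ we have $\nm{\nabla\ell}_j+\nm{\bU-\bk}_j\le C\ell^{1/2}$ and $|\ell_t|\le C$.

Let $\chi(\hat\bx)$ be a cutoff supported in $\{|\hat\bx|<1/2\}$ and equal to one on $\{|\hat\bx|\le1/4\}$. Let $\tilde\eta(\hat\bx)$ be a cutoff supported in $\{|\hat\bx'|<3/2,\ 0<x_3<3\}$ and equal to one near $\{|\hat\bx-\be_3|\le1,\ |\hat\bx|\ge1/5\}$. We define
\[
 \eta:=\chi\frac{x_3}{H}+(1-\chi)\tilde\eta,\qquad \bu_*:=\eta\bU.
\]
Then $\bu_*$ satisfies \eqref{bc}, and \eqref{geo} gives
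\begin{equation}\label{ustar}
 \nm{\eta}_2+\ell|\eta_t|\le C,\qquad \nm{\nabla\bu_*-\ell^{-1}\bk\otimes\be_3}_1+\ell\nm{\nabla^2\bu_*}_0\le C\ell^{-1/2}.
\end{equation}

On the sphere, $\ell=h+h^2/2+(1+h)(1+n_3)$. Hence $|\bn+\be_3|^2\le2\ell$ and $\mathrm dS=2\pi(1+h)^{-1}\mathrm d\ell$, so that
\begin{equation}\label{sphere}
 \int_{\partial B(t)}\frac{\mathrm dS}{\ell}=2\pi\log\frac1h+O(1),\qquad \int_{\partial B(t)}\frac{\mathrm dS}{\ell^2}\le\frac Ch.
\end{equation}
Poincar\'e's inequality, applied on vertical segments in the gap and on $\Omega$ elsewhere, yields
\begin{equation}\label{hardy}
 \int_{\Omega_t}\ell^{-2}|\bv|^2\dd\bx\le C\int_{\Omega_t}|\nabla\bv|^2\dd\bx,\qquad \bv\in H^1_0(\Omega_t).
\end{equation}

A \emph{weight} is a finite sum $w=\sum_ib_i(t)\ell^{k_i}$ with $b_i\ge0$ and $|k_i|\le2$. A weight varies by a bounded factor on each cell, so bounds of the form $\nm f_j\le Cw$ do not depend on the choice of $\kappa_0$. The constants in the next two lemmas are uniform as the gap closes.

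\begin{lemma}\label{lell}
Let $w$ be a weight and $\bv\in H^1_0(\Omega_t)$. If $\cL\bv=\divv\mathbb G$ with $\nm{\mathbb G}_0\le w$, then $\nm{\bv}_1\le C\ell w$. If $\cL\bv=\mathbf f$ with $\ell\nm{\mathbf f}_0\le w$, then $\nm{\bv}_2\le C\ell w$.
\end{lemma}

\begin{lemma}\label{lpar}
Suppose that
\begin{equation}\label{rho}
 \rho\simeq1+h_0/\ell,\qquad \ell|\nabla\rho|\le C\rho,\qquad \ell|\rho_t|\le CK\rho.
\end{equation}
Let $\bv\in W^{2,1}_6$ vanish on $\partial\Omega_t$, and let $w=\sum_ib_i\ell^{k_i}$ be a weight. Assume that $\ell^2|\rho\bv_t-\cL\bv|\le w$, and that $\nm{\bv}_1\le b\ell^k$ at $t=0$, where $b\ge0$ and $0\le k\le1$. Then
\begin{equation}\label{par}
 |\bv|+\ell|\nabla\bv|\le Cb\ell^k+C\sum_i\ell^{k_i}\min\big\{\|b_i\|_{L^\infty(0,t)},\ \ell^{-1/3}\|b_i\|_{L^6(0,t)}\big\}.
\end{equation}
\end{lemma}

If $b_i$ is nondecreasing, its term in \eqref{par} is at most $C\vartheta b_i(t)\ell^{k_i}$, where
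\begin{equation}\label{theta}
 \vartheta:=\min\{1,(h_0/\ell^2)^{1/6}\},\qquad (\ell^{1/2}+h_0)\vartheta\le Ch_0^{1/6}.
\end{equation}

\begin{proof}[Proof of Lemmas \ref{lell} and \ref{lpar}]
We combine (E) and (P) with an exponentially weighted energy estimate of Saint-Venant type.

\textbf{Step 1. The localizing function.} Put $\tau=\ell(\ell+h_0)$. Fix a point $(\bx_1,t_1)$, and let $\ell_1,\tau_1,w_1$ denote values at this point. In the product of a fixed ball containing $\Omega$ with $[0,t_1]$, let $D$ be the distance to $(\bx_1,t_1)$ for the length element $|\mathrm d\bx|/\ell+|\mathrm dt|/\tau$. Set
\[
 \phi=\exp(-\kappa D-t/h_0)\simeq e^{-\kappa D}.
\]
Then $|\nabla\phi|\le\kappa\phi/\ell$. For a small fixed $\kappa$ and $\bv\in H^1_0(\Omega_t)$, inequality \eqref{hardy} gives
\begin{align}
 -\int\cL\bv\cdot\phi^2\bv&=\int\mu\big(|\nabla(\phi\bv)|^2-|\nabla\phi|^2|\bv|^2\big)+(\mu+\lambda)\big(|\divv(\phi\bv)|^2-|\bv\cdot\nabla\phi|^2\big)\notag\\
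 &\ge c\int|\nabla(\phi\bv)|^2+\ell^{-2}\phi^2|\bv|^2.\label{coer}
\end{align}

For $h_0\le\epsilon\le1$, the function $\log\min\{\ell,\epsilon\}$ is $C\sqrt\epsilon$-Lipschitz in this metric, because $|\nabla\ell|\le C\ell^{1/2}$ and $\tau|\ell_t|/\ell\le C(\ell+h_0)$. Fixing $\epsilon$ small, we obtain
\[
 ce^{-\kappa D/20}\le\ell/\ell_1\le Ce^{\kappa D/20}.
\]
Consequently, for $n\ge1$,
\[
 \{D\le n\}\subset\{|\bx-\bx_1|\le Cne^{\kappa n/20}\ell_1,\ \ t_1-t\le Cne^{\kappa n/10}\tau_1\}.
\]
We sum over the shells $\{n-1\le D<n\}$ and use H\"older's inequality in time. For $|j|\le6$ and $t\le t_1$ this gives
\begin{equation}\label{shell}
 \int\phi^2\ell^j\dd\bx\le C\ell_1^{j+3},\qquad \int_0^{t_1}\!\!\int\phi^2\ell^jb_i^2\dd\bx\dd t\le C\ell_1^{j+3}\tau_1\beta_i^2,
\end{equation}
where $\beta_i=\min\{\|b_i\|_{L^\infty(0,t_1)},\tau_1^{-1/6}\|b_i\|_{L^6(0,t_1)}\}$.

\textbf{Step 2. The elliptic estimate.} Test the equation with $\phi^2\bv$ at time $t_1$. By \eqref{coer} and \eqref{shell},
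\[
 \int\ell^{-2}\phi^2|\bv|^2\le C\int\phi^2w^2\le C\ell_1^3w_1^2.
\]
The root mean square of $\bv$ on the doubled cell is thus at most $C\ell_1w_1$. Rescaling by $\ell_1$ and applying (E) proves Lemma \ref{lell}.

\textbf{Step 3. The parabolic estimate.} By \eqref{rho},
\[
 (\rho\phi^2)_t\le\rho\phi^2\Big(\frac{CK}\ell-\frac2{h_0}+\frac{2\kappa}\tau\Big)\le C(K^2h_0+\kappa)\frac{\phi^2}{\ell^2}.
\]
Indeed, $\rho\ell^2\simeq\tau$, and the first two terms have a positive sum only where $\ell\le CKh_0$; there $\rho\ell\le CKh_0$. For small $\kappa$ and $h_0$ the right side is absorbed by \eqref{coer}. Testing with $\phi^2\bv$ and using \eqref{shell}, we find
\[
 \int_0^{t_1}\!\!\int\frac{\phi^2|\bv|^2}{\ell^2}\le C\int\rho\phi^2|\bv|^2\Big|_{t=0}+C\int_0^{t_1}\!\!\int\frac{\phi^2w^2}{\ell^2}\le C\ell_1\tau_1Z^2,\qquad Z:=b\ell_1^k+\sum_i\ell_1^{k_i}\beta_i.
\]

Consider the doubled cell during the times $\max\{0,t_1-\tau_1\}<t<t_1$. If it lies near the ball, we use the frame that translates with the ball. Rescale space by $\ell_1$ and time by $\tau_1$. The change of frame contributes a bounded drift, and the coefficient of the time derivative is $\simeq1$ and Lipschitz in space.

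Since $\tau_1\min\{\tau_1,T\}\le Ch_0\ell_1^2$, we have $|t-s|/\ell_1\le C\sqrt{h_0}\,(|t-s|/\tau_1)^{1/2}$ on this cylinder. Hence $\ell\simeq\ell_1$ there, and by \eqref{rho} the coefficient is uniformly H\"older continuous in the rescaled time. All three terms on the right side of (P) are at most $CZ$. Since $\tau_1\ge\ell_1^2$, estimate \eqref{par} follows.
\end{proof}

\subsection{Harmonic decomposition of the effective viscous flux in the gap}

As in \cite{WZ}, we separate the response to the pressure from the other forces. Write $\bu=\bu_*+\bu_r+\bu_s$, where $\bu_r$ and $\bu_s$ vanish on $\partial\Omega_t$ and
\begin{equation}\label{split}
 \cL\bu_r=\rho(\dot\bu-\bg)-\cL\bu_*,\qquad \cL\bu_s=\nabla P.
\end{equation}
Then
\begin{equation}\label{F}
 F=\nu\divv(\bu_*+\bu_r)+F_s,\qquad F_s:=\nu\divv\bu_s-P.
\end{equation}
The equation for $\bu_s$ can be rewritten as
\begin{equation}\label{harm}
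 \nabla F_s=\mu\operatorname{curl}\operatorname{curl}\bu_s,
\end{equation}
so $F_s$ is harmonic. The following lemma takes the place of \eqref{berg}.

\begin{lemma}\label{lflux}
Let $\Theta\ge0$, and let $w$ be a weight with exponents in $[-1,0]$. If
\[
 \ell^2\nm{\nabla P}_0\le\Theta,\qquad \ell\nm{\nabla'P}_0\le w,
\]
then
\begin{equation}\label{flux}
 \ell\nm{\nabla F_s}_0\le C\big(w+\Theta\ell^{-1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{lell} gives $\nm{\nabla\bu_s}_1\le C\Theta/\ell$. For $j=1,2$, the field
\[
 \mathbf t_j=\chi\Big(\be_j+\frac{x_3}H\,\partial_jH\,\be_3\Big)
\]
is tangent to $\partial\Omega_t$. By \eqref{geo}, and because $\ell\simeq1$ where $\chi\ne1$, it satisfies $\nm{\mathbf t_j-\be_j}_1\le C\ell^{1/2}$. Hence
\[
 \mathbf t_j\cdot\nabla\bu_s=\partial_j\bu_s+\mathbf r_j,\qquad \nm{\mathbf r_j}_1\le C\Theta\ell^{-1/2}.
\]
This function vanishes on $\partial\Omega_t$ and solves
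\[
 \cL(\mathbf t_j\cdot\nabla\bu_s)=\divv\big[(\partial_jP+(\mu+\lambda)\divv\mathbf r_j)I+\mu\nabla\mathbf r_j\big].
\]
The first part of Lemma \ref{lell} now yields
\[
 \ell\nm{\nabla\partial_j\bu_s}_0\le C\big(w+\Theta\ell^{-1/2}\big),\qquad j=1,2.
\]
This bounds $\partial_jF_s=\nu\divv\partial_j\bu_s-\partial_jP$. In the third component of \eqref{harm} the purely vertical derivatives cancel:
\[
 \partial_3F_s=\mu\sum_{j=1}^2\partial_j\big(\partial_3u_s^j-\partial_ju_s^3\big).
\]
The same bound therefore holds for $\partial_3F_s$.
\end{proof}

\section{\textit{A priori} estimates}\label{s3}

Throughout this section, $(\rho,\bu,\bxi)$ is a classical solution on $[0,T]$ whose data satisfy \eqref{data}. We set
\begin{equation}\label{W}
 \delta=h_0^{1/12},\qquad \sigma=\frac{h_0}{8\Lambda^2\nu}\inf_{\rho\ge1/(2\Lambda)}P'(\rho),\qquad W=h^{-11/12}+\delta\Big(\frac{h_0}\ell\Big)^{1-\sigma}.
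\end{equation}
Let $\overline W(t)\ge W$ be the same expression with $\ell$ replaced by $h$. Since $\sigma\simeq h_0$, assumption \eqref{H} implies
\begin{equation}\label{Wint}
 \int_0^T\overline W\dd t\le C\delta\Big(1+\frac{h_0}\sigma\Big)\le C\delta,\qquad \max\{1,\ell^{-1/2}\}\le h^{-5/6}\le\delta W.
\end{equation}

\subsection{Bootstrap framework}

\begin{proposition}\label{prop}
Let $h_0$ be sufficiently small, and let $A$ be given by \eqref{A}. Suppose that \eqref{H} holds on $[0,T]$, together with
\begin{equation}\label{boot}
 |\bu|+\ell|\nabla\bu|\le K,\qquad |A|+\ell|\nabla A|+\ell|\nabla\rho|\le W.
\end{equation}
Then, on $[0,T]$,
\begin{equation}\label{better}
 |\bxi-\bxi_0|\le Ch_0K,\qquad |\bu|+\ell|\nabla\bu|\le C,\qquad \nm{A}_1+\ell\nm{\nabla\rho}_0\le C\delta W.
\end{equation}
\end{proposition}

The four lemmas below are proved under the hypotheses of this proposition.

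\subsection{Transport estimates and bootstrap improvement}

Along a particle path $X(s)$ we abbreviate $\ell(s)=\ell(X(s),s)$, and similarly for other functions.

\begin{lemma}\label{ltraj}
The density satisfies \eqref{rho}. Along every particle path, for $s\le t$,
\begin{equation}\label{path}
 \ell(s)\simeq\ell(t)+t-s,\qquad e(t,s):=\exp\Big(-\int_s^t\frac{|\dot h|}\ell\Big)\simeq\frac{\ell(t)}{\ell(s)},\qquad \frac{\rho P'(\rho)}\nu\ge2\sigma\frac{|\dot h|}\ell.
\end{equation}
\end{lemma}

\begin{proof}
Since $\dot\ell-\dot h=(\bu-(\dot\bc',0))\cdot\nabla\ell$, we deduce from \eqref{boot} and \eqref{Wint} that
\begin{equation}\label{elldot}
 \nm{\dot\ell-\dot h}_0\le CK\ell^{1/2}\le\ell W.
\end{equation}
Integration gives $\ell(s)\simeq\ell(t)+h(s)-h(t)$ and the first two claims in \eqref{path}. In particular, $\ell(0)\simeq\ell(t)+h_0$.

Next, $\divv\bu=\dot h/\ell+\operatorname{tr}A$. Therefore
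\[
 \frac{\mathrm d}{\mathrm ds}\log\rho\ge-C\overline W,\qquad \Big|\frac{\mathrm d}{\mathrm ds}\log(\rho\ell)\Big|\le C\overline W.
\]
For small $h_0$ it follows that $\rho\ge1/(2\Lambda)$, $\rho\ell\ge h_0/(2\Lambda)$ and $\rho\ell\simeq\ell+h_0$. The definition of $\sigma$ gives the last claim in \eqref{path}.

The vector $\bq:=\ell\nabla\log\rho$ solves
\begin{equation}\label{q}
 \dot\bq+\ell^{-1}\mathsf N\bq=\mathsf M\bq-\ell\nabla\divv\bu,\qquad \mathsf N=\be_3\otimes\bk-\dot hI,\qquad \mathsf M=\frac{\dot\ell-\dot h}\ell I-A^\top,
\end{equation}
where $\nm{\mathsf M}_0+\ell|\nabla\divv\bu|\le CW$. Note that $\mathsf N\bq=(|\dot h|\bq',\bk'\cdot\bq')$. The propagator of the left side is thus
\[
 \mathsf E(t,s)\mathbf f=\Big(e(t,s)\mathbf f',\ f_3-\int_s^t\frac{\bk'(r)\cdot\mathbf f'}{\ell(r)}\,e(r,s)\dd r\Big).
\]
Because $|\bk'|\le C|\dot h|$, it satisfies
\begin{equation}\label{E}
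 |\mathsf E(t,s)|\le C,\qquad |(\mathsf E(t,s)\mathbf f)'|\le C\frac{\ell(t)}{\ell(s)}|\mathbf f|.
\end{equation}
Gronwall's inequality gives $|\bq|\le C$. The bound for $\rho_t=-\bu\cdot\nabla\rho-\rho\divv\bu$ then follows from \eqref{boot}.
\end{proof}

\begin{lemma}\label{lvel}
We have $|\bu|+\ell|\nabla\bu|\le C$, $|\dot\bxi|\le C\log(1/h)$, and
\begin{equation}\label{vel}
 \ell|\nabla(\bu-\bu_*)|\le C\min\big\{1,\ h_0+(\ell/h_0)^{1/2}\big\}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{press}, $|P|\le C\rho\le C/\ell$. Hence \eqref{boot} and \eqref{sphere} give $|\dot\bxi|\le CK\log(1/h)$, and so $\|\dot\bxi\|_{L^6(0,T)}\le CK^2h_0^{1/6}$. The field $\bv=\bu-\bu_*$ vanishes on the boundary and satisfies
\[
 \rho\bv_t-\cL\bv=\cL\bu_*-\nabla P+\rho(\bg-\bu\cdot\nabla\bu-\partial_t\bu_*).
\]
From \eqref{ustar} and \eqref{rho} we obtain
\begin{equation}\label{src}
 \ell^2|\rho\bv_t-\cL\bv|\le CK^2(\ell^{1/2}+h_0)+C\ell|\dot\bxi|.
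\end{equation}
Lemma \ref{lpar} and \eqref{theta} imply
\[
 |\bv|+\ell|\nabla\bv|\le C+CK^2h_0^{1/6}\le C.
\]
This proves the first two claims. It also shows that \eqref{src} holds with $K$ replaced by a constant. At $t=0$ we have $\ell\ge h_0$, so $\nm{\bv}_1\le C(\ell/h_0)^{1/2}$. A second application of Lemma \ref{lpar} yields \eqref{vel}.
\end{proof}

\begin{lemma}\label{lacc}
We have $\ell\nm{\rho\dot\bu}_0\le C\delta W$, and consequently
\begin{equation}\label{ur}
 \nm{\nabla\bu_r}_1\le C\delta W.
\end{equation}
\end{lemma}

\begin{proof}
Let $S$ be the supremum of $(|\dot\bu|+\ell|\nabla\dot\bu|)/W$ over the fluid region for $0\le t\le T$. It is finite by Lemma \ref{lloc}. The sphere moves rigidly with the fluid, and
\[
 |\dot{\mathbb T}|+|\mathbb T|\le C\big(|\nabla\dot\bu|+\ell^{-2}\big).
\]
Differentiating the equations of the ball and using \eqref{sphere}, we get
\begin{equation}\label{jerk}
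 |\ddot\bxi|\le C\int_{\partial B(t)}\Big(\frac{SW}\ell+\frac1{\ell^2}\Big)\dd S\le\frac{C(1+S)}h.
\end{equation}

The material derivative of the momentum equation reads
\[
 \rho(\partial_t+\bu\cdot\nabla)\dot\bu-\cL\dot\bu=(\cL\bu-\nabla P)\divv\bu+[\bu\cdot\nabla,\cL]\bu+\nabla(\rho P'\divv\bu)+\nabla\bu^\top\nabla P.
\]
By \eqref{boot} and Lemma \ref{lvel}, the right side is bounded by
\[
 C(|\nabla\bu|+\rho)(|\nabla^2\bu|+|\nabla\rho|)\le C\ell^{-2}W.
\]

On the sphere, $\dot\bu$ equals the affine field $\mathbf b=\bU_t+\bU\cdot\nabla\bU$. It satisfies
\[
 |\mathbf b|+|\nabla\mathbf b|\le C\log(1/h)\le C\delta W,\qquad |\mathbf b_t|\le C(1+S)/h.
\]
Thus $\bv=\dot\bu-\eta\mathbf b$ vanishes on the boundary, $\nm{\bv}_1\le Ch_0^{-1/2}$ at $t=0$, and
\[
 \ell^2|\rho\bv_t-\cL\bv|\le CW+C(\ell+h_0)SW+C(1+S)\ell/h.
\]
We apply Lemma \ref{lpar}, using \eqref{theta} for the first two terms. For the third we use $\|1/h\|_{L^6(0,t)}\le Ch^{-5/6}\le C\delta W$. The result is
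\[
 |\dot\bu|+\ell|\nabla\dot\bu|\le C(\vartheta+\delta+\delta S)W.
\]
Hence $S\le C$. Multiplying by $\rho\ell\simeq\ell+h_0$ and using \eqref{theta} once more gives the first claim. Estimate \eqref{ur} follows from \eqref{split}, \eqref{ustar}, \eqref{Wint} and Lemma \ref{lell}.
\end{proof}

We now bound the density in terms of the finite quantity
\[
 \Phi:=\sup_{0\le t\le T}\ \sup_{\bx\in\Omega_t}\frac{\ell\nm{\nabla F}_0}W.
\]
The essential point is that, for horizontal derivatives, $\Phi$ appears with a small factor.

\begin{lemma}\label{lden}
The following bounds hold, and they remain true with $P$ in place of $\rho$:
\begin{equation}\label{den}
 \ell^2\nm{\nabla\rho}_0\le C(1+\Phi),\qquad \ell\nm{\nabla\rho}_0\le C(\delta+\Phi)W,\qquad \ell\nm{\nabla'\rho}_0\le C\delta(1+\Phi)W.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1. Pairs of particles.} Fix $t$ and two distinct particle paths $X,Y$, and put $\by(s)=(Y(s)-X(s))/\ell(X(s),s)$. While $|\by|$ is small, the two particles are joined within the cell by an arc of length at most $C|Y-X|$. Integrating \eqref{A} along this arc and using \eqref{elldot} and $\ell|\nabla\ell^{-1}|\le W$, we find
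\[
 \frac{\mathrm d\by}{\mathrm ds}=\ell^{-1}\mathsf N^\top\by+O(\overline W|\by|).
\]
The backward propagator of the principal part is $\mathsf E(t,s)^\top$. By \eqref{E} and Gronwall's inequality, there is a fixed $\kappa_1>0$ such that
\begin{equation}\label{pair}
 |\by(t)|\le\kappa_1\quad\Longrightarrow\quad|\by(s)|\le C|\by(t)|<\kappa_0\quad\text{for }0\le s\le t.
\end{equation}

Since $\nu\divv\bu=F+P$, equation \eqref{q} becomes
\[
 \dot\bq+\ell^{-1}\mathsf N\bq+\nu^{-1}\rho P'\bq=\mathsf M\bq-\nu^{-1}\ell\nabla F.
\]
Let $\bz(s)$ stand for either of the quantities
\[
 \bq(X(s),s),\qquad \frac{\bq(Y(s),s)-\bq(X(s),s)}{|\by(t)|^\alpha}\quad(|\by(t)|\le\kappa_1).
\]
Weighted bounds for $\bz(t)$ or $\bz'(t)$, valid for all such paths, imply the same bounds for $\nm{\bq}_0$ or $\nm{\bq'}_0$. By \eqref{boot} and \eqref{press}, $\ell|\nabla(\rho P')|\le CW$. Using \eqref{pair}, we obtain in both cases
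\begin{equation}\label{z}
 \Big|\frac{\mathrm d\bz}{\mathrm ds}+\ell^{-1}\mathsf N\bz+\nu^{-1}\rho P'\bz\Big|\le C\big(\nm{\bq}_0+\Phi\big)W,\qquad |\bz(0)|\le C\ell(0),
\end{equation}
with all coefficients evaluated along $X$.

\textbf{Step 2. A rough bound.} Let $Q=\sup\nm{\bq}_0/(\delta+\ell)$. Since $\delta+\ell(s)\le C(\delta+\ell(t))$, Duhamel's formula together with \eqref{E} and \eqref{Wint} gives $Q\le C(1+\Phi)+C\delta Q$. Therefore
\begin{equation}\label{rough}
 \nm{\bq}_0\le C(1+\Phi)(\delta+\ell).
\end{equation}
We have $\ell\nabla\rho=\rho\bq$, $\ell\nabla P=\rho P'\bq$ and $\nm\rho_0+\nm{\rho P'}_0\le C\rho$. Thus \eqref{rough} proves the first bound in \eqref{den}. Where $\ell\ge h_0$ we have $\rho\le C\le C\delta W$, so it also proves the other two bounds there.

\textbf{Step 3. The narrow part of the gap.} Suppose that $l:=\ell(t)\le h_0$. Then $\rho(t)\simeq h_0/l$, $\ell(0)\simeq h_0$, and $\ell(s)\le Ch_0$ along the path. By \eqref{rough}, the source in \eqref{z} is at most $C(\delta+\Phi)W$.

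The damping bound in \eqref{path} and the first bound in \eqref{E} give
\[
 |\bz(t)|\le Ch_0\Big(\frac l{h_0}\Big)^{2\sigma}+C(\delta+\Phi)\int_0^t\Big(\frac l{\ell(s)}\Big)^{2\sigma}W(s)\dd s.
\]
Because $\ell(s)\simeq l+t-s$ and $\ell(s)\ge h(s)$, the integral is at most
\[
 C\int_0^{h_0}\Big(\frac ly\Big)^\sigma y^{-11/12}\dd y+C\delta h_0^{1-\sigma}l^{2\sigma}\int_l^\infty y^{-1-\sigma}\dd y\le C\delta\Big(1+\frac{h_0}\sigma\Big)\Big(\frac l{h_0}\Big)^\sigma.
\]
Since $\sigma\simeq h_0\le\delta^2$, we conclude that
\[
 \rho|\bz(t)|\le C(\delta+\Phi)\,\delta\,(h_0/l)^{1-\sigma}\le C(\delta+\Phi)W.
\]

For the horizontal part we use the second bound in \eqref{E} and $h(s)\ge c(t-s)$:
\[
 |\bz'(t)|\le Cl+C(\delta+\Phi)\int_0^\infty\frac l{l+y}\Big[y^{-11/12}+\delta\Big(\frac{h_0}{l+y}\Big)^{1-\sigma}\Big]\dd y\le C(1+\Phi)\,l\,W.
\]
The last step uses $l^{-11/12}\le h^{-11/12}$. Hence $\rho|\bz'(t)|\le Ch_0(1+\Phi)W$, which completes the proof.
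\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
The first two bounds in \eqref{better} follow from Lemma \ref{lvel}. By Lemma \ref{lden}, we may apply Lemma \ref{lflux} with $\Theta=C(1+\Phi)$ and $w=C\delta(1+\Phi)W$. In view of \eqref{Wint}, this yields
\[
 \ell\nm{\nabla F_s}_0\le C\delta(1+\Phi)W.
\]
Combining this with \eqref{F}, \eqref{ustar} and \eqref{ur}, we get $\Phi\le C\delta(1+\Phi)$. Thus $\Phi\le C\delta$ for small $h_0$.

The second bound in \eqref{den} now gives $\ell\nm{\nabla\rho}_0+\ell\nm{\nabla P}_0\le C\delta W$, and Lemma \ref{lell} gives $\nm{\nabla\bu_s}_1\le C\delta W$. Adding \eqref{ustar} and \eqref{ur}, we obtain $\nm A_1\le C\delta W$.
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{s4}

\begin{proof}[Proof of Theorem \ref{t1}]
Lemma \ref{lloc} provides a local classical solution. At $t=0$,
\[
 \cL(\bu_0-\bu_*)=\rho_0(\mathbf a_0-\bg)+\nabla P(\rho_0)-\cL\bu_*.
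\]
By \eqref{data}, \eqref{ustar} and Lemma \ref{lell}, $\nm A_1\le Ch_0^{-1/2}\le C\delta W$ initially. For small $h_0$, all the inequalities in \eqref{H} and \eqref{boot} are therefore strict at $t=0$.

Let $T_*$ be the supremum of those $T$ for which the classical solution exists on $[0,T]$ and satisfies these inequalities. Then $0<T_*\le2\Lambda h_0$, and \eqref{better} holds on $[0,T_*)$.

Suppose that the decreasing function $h$ had a positive limit at $T_*$. The center moves only by $O(h_0)$, so the ball would stay at a positive distance from $\partial\Omega$. By \eqref{rho} and \eqref{better}, the norms $\|\rho\|_{C^{1,\alpha}}$, $\|1/\rho\|_{L^\infty}$ and $\|\bu\|_{C^{2,\alpha}}$ would remain bounded. A classical solution is compatible at every time, so Lemma \ref{lloc} would continue it beyond $T_*$. By \eqref{better}, the inequalities \eqref{H} and \eqref{boot} would be strict at $T_*$, and by continuity they would persist for a longer time. This contradicts the definition of $T_*$.

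Hence $h\to0$ as $t\uparrow T_*$. Since $\dot\bxi$ is integrable, $\bxi$ has a limit at $T_*$. Estimates \eqref{hit} and \eqref{bounds} follow from \eqref{better} and \eqref{rho}.

It remains to compute the force. On the sphere, \eqref{ustar}, \eqref{vel}, $|P|\le C(1+h_0/\ell)$ and $|\bn+\be_3|^2\le2\ell$ give
\[
 \Big|\mathbb T\bn+\frac{(\mu\bk',\nu\dot h)}\ell\Big|\le\frac C\ell\Big(h_0+\min\big\{1,(\ell/h_0)^{1/2}\big\}\Big).
\]
Integrating with $\mathrm dS=2\pi(1+h)^{-1}\mathrm d\ell$ and using \eqref{sphere}, we arrive at \eqref{drag}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Here constants may depend on $\rho_0$ and $\bxi_0$. Let $\bar\bu$ solve $\cL\bar\bu=\nabla P(\rho_0)-\rho_0\bg$ in $\Omega_0$ with the boundary values \eqref{bc}. It is smooth, and Lemma \ref{lell} gives $\nm{\bar\bu-\bu_*}_2\le C\ell^{1/2}$. In particular, $\nm{\bar\bu}_1\le C$.

Compute $\dot\bxi(0)$ from the stress of $(\rho_0,\bar\bu)$, and let $\mathbf b=\bU_t+\bU\cdot\nabla\bU$ be the resulting affine field. By \eqref{sphere}, its coefficients are $O(K)$. Let $d=|\bx-\bc(0)|-1$, and let $\chi_0\in C_c^\infty(-1,1)$ equal one near zero. We set $\bu_0=\bar\bu+\boldsymbol\zeta$, where
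\[
 \boldsymbol\zeta=\tfrac12d^2\chi_0(K^4d/\ell)\,\rho_0\big(\mu I+(\mu+\lambda)\bn\otimes\bn\big)^{-1}\mathbf b.
\]
For small $h_0$ this correction vanishes near $\partial\Omega$. On the sphere, $\boldsymbol\zeta$ and $\nabla\boldsymbol\zeta$ vanish, while $\cL\boldsymbol\zeta=\rho_0\mathbf b$. The stress on the ball is thus unchanged, and $\mathbf a_0=\rho_0^{-1}\cL\boldsymbol\zeta$ has the required boundary values.

Finally, $|\nabla^j\boldsymbol\zeta|\le CK(K^{-4}\ell)^{2-j}$ for $0\le j\le4$. Interpolation between $j=1$ and $j=2$ gives $\nm{\boldsymbol\zeta}_1\le C$, and the cases $2\le j\le4$ give $\nm{\mathbf a_0}_1\le CK^9\le h_0^{-1/2}$. Thus \eqref{data} holds with a constant $\Lambda$ independent of $h_0$, and Theorem \ref{t1} applies.
\end{proof}

\end{document}
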